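\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hH}{\widehat H}
\newcommand{\hG}{\widehat G}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\title{On the largest eigenvalues of kernel random matrices\\ when $n\to\infty$ and $p/n$ is bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take $n$ independent uniform points $x_i$ on the unit sphere of $\R^p$, and form the matrix with off-diagonal entries $f(\sqrt p\langle x_i,x_j\rangle)$. This is a null model for kernel principal component analysis, for thresholded correlation matrices and for random geometric graphs.

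We prove that its largest eigenvalues have Tracy--Widom fluctuations for every non-affine $f$ satisfying mild growth and regularity conditions. The function may be discontinuous and the kernel indefinite. The ratio $p/n$ need only be bounded below, and may tend to infinity at any speed. The centering and scaling are explicit. In general the centering differs from the edge of the usual Gaussian equivalent model by more than the size of the fluctuations.

As an application, the second eigenvalue of a dense random geometric graph is asymptotically Tracy--Widom, and it reveals the geometry exactly up to dimension $p\asymp n^{7/3}$.
\end{abstract}

\section{Introduction}

Many spectral methods apply principal component analysis (PCA) to a nonlinear transform of a Gram matrix. Kernel PCA does so by design. Covariance thresholding \cite{DM} does so to find sparse components, and a similarity graph does so by rounding each inner product to $0$ or $1$. To decide whether a leading eigenvalue of such a matrix reflects structure, one needs its distribution when the data are pure noise.

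For ordinary PCA this distribution is known. Write $W_1$ for the real Tracy--Widom law and $W_1^{(k)}$ for its joint version for $k$ eigenvalues (see \textbf{A0}).

\begin{theorem}[Johnstone \cite{J}, Soshnikov \cite{S}, El Karoui \cite{EK03}]\label{th:old}
Let $X$ be $n\times p$ with independent standard normal entries. Suppose $n,p\to\infty$ and $p/n$ has a limit in $[0,\infty]$. The $k$ largest eigenvalues of $XX^T$, centered at $(\sqrt n+\sqrt p)^2$ and divided by $(\sqrt n+\sqrt p)(n^{-1/2}+p^{-1/2})^{1/3}$, converge in law to $W_1^{(k)}$.
\end{theorem}

The limits $0$ and $\infty$ are the subject of \cite{EK03}, our starting point. For $p\asymp n$ the theorem has been extended to non-Gaussian entries \cite{PY} and to correlation matrices \cite{BPZ}. It now also covers vectors with dependent coordinates whose quadratic forms concentrate \cite{CL}; see \cite{BX,FMPW} for earlier steps.

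Less is known after a nonlinear transformation. El Karoui \cite{EK10} studied a scaling in which the kernel linearizes. In the scaling where it does not, Cheng and Singer \cite{CS} and Do and Vu \cite{DV} found the limiting spectral distribution, and Fan and Montanari \cite{FM} found the limit of the norm. Polynomial relations between $n$ and $p$ are treated in \cite{LuY,KNH}. These are first order results. To our knowledge the fluctuations of the extreme eigenvalues have not been determined, outside the range $p\gg n^3$ where the entries become independent in total variation \cite{BDER}.

Let $x_1,\dots,x_n$ be independent and uniform on the unit sphere of $\R^p$; one may think of the normalized rows of $X$. Put
\[
g_{ij}=\sqrt p\,\langle x_i,x_j\rangle,\qquad K_{ij}=\frac{f(g_{ij})}{\sqrt n}\quad(i\ne j),\qquad K_{ii}=0 .
\]
The polynomials $1$, $q_1(s)=s$ and $q_2(s)=(s^2-1)\sqrt{(p+2)/(2p-2)}$ are orthonormal for the law of $g=g_{12}$. Set
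\begin{gather*}
a_0=\E f(g),\qquad a_d=\E f(g)q_d(g),\qquad b^2=\operatorname{Var}f(g)-a_1^2,\qquad \nu=b^2-a_2^2,\\
\gamma_1=\sqrt{\frac np},\qquad \gamma_2=\sqrt{\frac{2n}{(p-1)(p+2)}},\qquad
Z(w)=\frac1w+\nu w+\sum_{d=1}^2\frac{a_d^2\,w}{1-a_d\gamma_dw}.
\end{gather*}
Let $w_*$ be the smallest positive zero of $Z'$, which exists by \textbf{A1}, and define
\[
E_+=Z(w_*),\qquad \mu_{np}=E_+-\frac{a_0}{\sqrt n},\qquad \sigma_{np}=n^{-2/3}\Big(\frac{Z''(w_*)}2\Big)^{1/3}.
\]

The function $f$ may depend on $n$. We assume that, for fixed $c_0\in(0,1]$ and $C_0$,
\begin{enumerate}
\item[(i)] $|f(s)|\le C_0(1+|s|)^{C_0}$, and $\int|f(s+u)-f(s)|^2\exp(-s^2/4)\,ds\le C_0|u|^{c_0}$ for $|u|\le1$;
\item[(ii)] $b^2\ge c_0$;
\item[(iii)] either $a_0\ge c_0$ or $a_0\le C_0/n$.
\end{enumerate}
Condition (i) allows polynomials, indicators of intervals, and hard or soft thresholding. When $p\gtrsim n$, any fixed $f$ that satisfies (i) and is not almost everywhere affine satisfies (ii) and (iii) for large $n$. Indeed, the expectations involved differ from their Gaussian values by $O(1/p)$.

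If $a_0\ge c_0$, then $K$ has a trivial eigenvalue close to $a_0\sqrt n$, and we discard it. Let $l_1\ge l_2\ge\cdots$ be the remaining eigenvalues.

\begin{theorem}\label{th:main}
Assume (i)--(iii). If $n\to\infty$ and $p\ge c_0n$, then for every fixed $k$,
\[
\Big(\frac{l_1-\mu_{np}}{\sigma_{np}},\dots,\frac{l_k-\mu_{np}}{\sigma_{np}}\Big)\overset{\mathcal L}{\longrightarrow}W_1^{(k)} .
\]
\end{theorem}

No upper bound on $p$ is required. Replacing $f$ by $-f$ gives the corresponding statement for the smallest eigenvalues. For $f(s)=s$ the formulas give $E_+=2+\gamma_1$ and $\sigma_{np}=n^{-2/3}(1+\gamma_1)^{4/3}$. These are the constants of Theorem~\ref{th:old} for $(XX^T-pI)/\sqrt{np}$.

Setting $\gamma_2=0$ in $Z$ gives the law of \cite{CS}, which is that of a Wishart matrix plus an independent Wigner matrix. When $p\asymp n$ and $|a_2|\gtrsim1$, this moves $E_+$ by about $|a_2|^3\gamma_2w_*^2\asymp n^{-1/2}$, far more than $\sigma_{np}$. A largest root test calibrated on that model would have asymptotic level $0$ or $1$.

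\subsection{Two applications}

Suppose $n$ independent Gaussian variables are each observed $p+1$ times. Their sample correlations have the joint law of the $\langle x_i,x_j\rangle$. Theorem~\ref{th:main} therefore gives the null distribution of the top eigenvalue of the correlation matrix thresholded at a fixed multiple of $p^{-1/2}$.

Next fix $\varpi\in(0,1)$. Join $i\ne j$ when $g_{ij}\ge u$, where $\PP(g\ge u)=\varpi$. Let $\lambda_2$ be the second largest adjacency eigenvalue of this random geometric graph, and put
\[
T_n=n^{2/3}\Big(\frac{\lambda_2+\varpi}{\sqrt{n\varpi(1-\varpi)}}-2\Big).
\]
Let $\phi_\varpi$ be the standard normal density at its upper $\varpi$-quantile.

\begin{corollary}\label{cor}
If $p\ge c_0n$, then $(\lambda_2/\sqrt n-\mu_{np})/\sigma_{np}\to W_1$ in law. If moreover $p/n^{7/3}\to\beta\in(0,\infty]$, then
\[
T_n\overset{\mathcal L}{\longrightarrow}W_1+\beta^{-1/2}\Big(\frac{\phi_\varpi}{\sqrt{\varpi(1-\varpi)}}\Big)^3 .
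\]
If instead $p/n^{7/3}\to0$, then $T_n\to+\infty$ in probability.
\end{corollary}

The case $\beta=\infty$ is the Erd\H os--R\'enyi behavior. So a test based on the limit of $T_n$ loses its power at $p\asymp n^{7/3}$, although the two graph models can be told apart up to $p\asymp n^3$ \cite{BDER}.

\subsection{Conclusions and organization}

The Tracy--Widom approximation survives nonlinear transformation of the inner products, and calibrating it requires only four one-dimensional integrals of $f$. We do not treat non-spherical data. Nor do we treat $p/n\to0$, since the duality between $n$ and $p$ used in \cite{EK03} is not available for nonlinear $f$.

Section 2 reduces Theorem~\ref{th:main} to three propositions. Section 3 describes the obstacles and states three facts about a single column of $K$. The propositions are proved in Section 4. Background and technical lemmas are in the appendices.

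\section{Outline of the proof}

We follow the three-step scheme of Erd\H os, Schlein, Yau and their collaborators \cite{EY}: prove a local law, treat a matrix with a small Gaussian component, and remove that component by comparison.

Constants may depend on $c_0$ and $C_0$ but not on $n$ or $p$. An event has \emph{high probability} if its complement has probability $O(n^{-D})$ for every $D$. We write $X\prec\Phi$, or $X=O_\prec(\Phi)$, if for each $\eps'>0$ we have $|X|\le n^{\eps'}\Phi$ with high probability, uniformly in the parameters.

Two standard remarks will be used without comment. The variables we integrate have moments bounded by powers of $n$. So a bound $X\prec\Phi$ with deterministic $\Phi\ge n^{-C}$ passes to $L^q$ norms and to conditional expectations. Also, our functions of the spectral parameter $z$ have polynomially bounded Lipschitz constants. So bounds that are uniform in $z$ hold simultaneously in $z$, by a net argument.

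\subsection{Interpolating matrices and the local law}

Let $h=f-a_0-a_1q_1$, so that $\E h(g)^2=b^2$. Let $(\xi_{ij})$ be a symmetric array of otherwise independent centered Gaussians, independent of the points, with variance $1$ off the diagonal and $2$ on it. For a deterministic symmetric array $\theta_{ij}\in[0,1]$, define
\begin{equation}\label{eq:H}
\sqrt n\,H_{ij}=\mathbf 1_{i\ne j}\big(a_1g_{ij}+\theta_{ij}h(g_{ij})\big)+b\sqrt{1-\theta_{ij}^2}\;\xi_{ij},
\qquad \hH=H+a_0\sqrt n\,ee^T,
\end{equation}
where $e=n^{-1/2}(1,\dots,1)^T$. For $\theta\equiv1$ we have $\hH=K+a_0n^{-1/2}I$. Call $H$ \emph{$t$-admissible} if every $\theta_{ij}\ge1-t$.

For $z=E+\ii\eta$, put $G=(z-H)^{-1}$, $\hG=(z-\hH)^{-1}$ and $w=n^{-1}\tr G$. Let $w_c(z)$ be the Cauchy transform that solves $Z(w_c)=z$ (see \textbf{A1}). With constants $c_2$ small and $C_1$ large, set
\[
\cD=\{z:\ E_+-c_2\le E\le n,\ \ n^{-2/3}\le\eta\le C_1\},\qquad \alpha(z)=\min(1,|z-E_+|^{1/2}).
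\]

\begin{proposition}\label{pr:local}
Assume (i) and (ii), and let $H$ be $t$-admissible with $0\le t\le n^{-1/4}$. On $\cD$,
\begin{equation}\label{eq:ll}
w-w_c\prec\frac1{n\eta}+t .
\end{equation}
If $t=0$, then in addition
\begin{equation}\label{eq:ll2}
w-w_c\prec\frac1\alpha\Big(\frac{|\im w_c|}{n\eta}+\frac1{(n\eta)^2}+\frac1n\Big),
\qquad (\lambda_{\max}(H)-E_+)_+\prec n^{-2/3},
\end{equation}
and $e^TGe\prec n^{1/3}$ on the part of $\cD$ where $E\ge E_+$.
\end{proposition}

\subsection{Adding and removing a Gaussian component}

Fix
\[
\delta=c_0/50,\qquad \eps=\delta/200,\qquad t_0=n^{-1/3+\eps},\qquad \ell_\pm=n^{-2/3\pm\eps},\qquad \bar\eta=n^{-2/3-4\eps}.
\]
For $0\le i\le n$, let $H^{[i]}$ have $\theta_{jl}=1$ when $\max(j,l)\le i$, and $\theta_{jl}=\sqrt{1-t_0}$ otherwise. All these matrices are $t_0$-admissible. As for $K$, the top eigenvalue of $\hH$ is called trivial and discarded when $a_0\ge c_0$.

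\begin{proposition}\label{pr:gauss}
The $k$ largest nontrivial eigenvalues of $\hH^{[0]}$, centered at $E_+$ and divided by $\sigma_{np}$, converge in law to $W_1^{(k)}$.
\end{proposition}

Define the smoothed counting function
\[
\cN(E)=-\frac1\pi\int_E^{E_++2\ell_+}\im\tr\hG(x+\ii\bar\eta)\,dx .
\]

\begin{proposition}\label{pr:comp}
Let $F:\R^k\to\R$ and its derivatives up to order four be bounded, and let $|E_j-E_+|\le\ell_+$. The values of $\E F(\cN(E_1),\dots,\cN(E_k))$ for $\hH^{[n]}$ and for $\hH^{[0]}$ differ by $o(1)$.
\end{proposition}

\subsection{Proof of Theorem~\ref{th:main}}

This last step is as in \cite{EYY}. Let $\hH$ be $\hH^{[n]}$ or $\hH^{[0]}$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be its nontrivial eigenvalues, and $N(E)$ the number of them above $E$. With probability tending to one, $\lambda_1\le E_++\ell_+$. For $\hH^{[0]}$ this follows from Proposition~\ref{pr:gauss}, and for $\hH^{[n]}$ it is shown in \textbf{A6}.

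Take $|E-E_+|\le\ell_+$. An eigenvalue $\lambda$ contributes a number in $[0,1]$ to $\cN(E)$. Suppose $\lambda$ is at distance at least $\ell_-$ from both ends of the interval of integration. Then this number differs from the indicator of the interval by at most
\[
C\,\frac{\bar\eta}{\ell_-}\cdot\frac{\ell_+^2}{(\lambda-E_+)^2+\ell_+^2}.
\]
By \eqref{eq:ll} at $E_++\ii\ell_+$ and interlacing, these errors sum to $O_\prec(n^{-3\eps}\,n\ell_+t_0)=O_\prec(n^{-\eps})$. So, with probability tending to one,
\[
N(E+\ell_-)-\tfrac14\le\cN(E)\le N(E-\ell_-)+\tfrac14 .
\]
Choose $F(u)=\prod_j\psi(u_j-j+1)$, with $\psi$ smooth and nonincreasing, equal to $1$ up to $1/4$ and to $0$ from $3/4$ on. Then
\[
\PP(\lambda_j\le E_j-\ell_-,\ j\le k)-o(1)\le\E F\le\PP(\lambda_j\le E_j+\ell_-,\ j\le k)+o(1).
\]
The distribution function of $W_1^{(k)}$ is continuous and $\ell_-=o(\sigma_{np})$. Propositions \ref{pr:gauss} and \ref{pr:comp} therefore give the theorem. \hfill$\square$

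\section{Further remarks and agenda}

Resampling $x_i$ changes a whole row and column of $K$, so the usual entry by entry comparison is unavailable. One could view $K$ as a Gram matrix of feature vectors and try to use \cite{FMPW,CL}. But the feature dimension is far larger than $n$ and the inner product is indefinite. Moreover, quadratic forms in the features do not concentrate at the Frobenius scale, even for the quadratic features $xx^T$.

We work instead with the columns of $K$, each conditioned on the other points. Their covariances involve two more matrices, and the local law closes once the traces of $G$ against these are included. In the comparison we change one row and column at a time, in the spirit of the column replacement of \cite{PY}. Fourth moments do not match. However, the mismatch carries a factor $t_0$, so it suffices to gain a small power of $n$. The gain comes from a central limit theorem for the projections of a column on the edge eigenvectors.

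Let $q_d$, $d\ge0$, be the orthonormal polynomials of $g$. Put $P_d(s)=q_d(\sqrt p\,s)/q_d(\sqrt p)$, and let $L_d$ be the matrix $(P_d(\langle x_j,x_l\rangle))_{jl}$. It has unit diagonal, and for $d=1,2$ its other entries are $\gamma_dq_d(g_{jl})/\sqrt n$.

Split the indices into $O(1)$ fixed blocks of size at most $p/8$. Call a subfamily of the points \emph{good} if $|g_{jl}|\le\log n$ for $j\ne l$, and its Gram matrix on any union of two blocks has spectrum in $[1/8,3]$. The whole family is good with high probability, by the singular value bounds for Gaussian matrices \cite{DS}.

In the next three facts, a good subfamily $(x_j)$ not containing $x_i$ is held fixed, and vectors and matrices are indexed by it. Let $Y_j=\sqrt nH_{ij}$ and $D=\operatorname{diag}(\theta_{ij})_j$. The $\theta_{ij}\in[0,1]$ are arbitrary.

\begin{fact}\label{f:cov}
We have $\|L_d\|\le C$ for all $d\ge1$, and $\|L_2-I\|_F\prec1$. Moreover
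\[
\E YY^T=a_1^2L_1+b^2I+D\big(a_2^2(L_2-I)+R\big)D,\qquad\|R\|_F\prec n^{-1/2}.
\]
The matrix $(\E\, Y_jq_d(g_{il}))_{jl}$ equals $a_1L_1$ for $d=1$ and $a_2DL_2$ for $d=2$.
\end{fact}

\begin{fact}\label{f:conc}
Let $U_j$ and $U_j'$ be centered measurable functions of $(g_{ij},\xi_{ij})$ with a common polynomial bound. For deterministic $u$ and $A$,
\[
u^TU\prec\|u\|,\qquad \|AU\|\prec\|A\|_F,\qquad U^TAU'-\E\,U^TAU'\prec\|A\|_F .
\]
\end{fact}

\begin{fact}\label{f:clt}
If $u$ is real, $\|u\|\le1$ and $\|u\|_\infty\le n^{-1/4}$, then the third and fourth cumulants of $u^TY$ are $O(n^{-\delta})$.
\end{fact}

These are proved in \textbf{A2}--\textbf{A4}.

\section{Study of asymptotics}

\subsection{The local law: proof of Proposition~\ref{pr:local}}

\paragraph{Preliminaries}
For an index set $T$ of bounded size, let $G^{(T)}$ be the resolvent of $H$ with the rows and columns in $T$ removed, padded with zeros. Let $y_i$ and $v_i^d$ be the $i$th columns of $H$ and $L_d$, and let $\mathbf 1_i$ be the $i$th basis vector. Schur's formula gives
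\begin{gather}
\zeta_i:=\frac1{G_{ii}}=z-H_{ii}-y_i^TG^{(i)}y_i,\qquad
\chi_i^d:=\frac{(L_dG)_{ii}}{G_{ii}}=1+(v_i^d)^TG^{(i)}y_i,\notag\\
G-G^{(i)}=G_{ii}(\mathbf 1_i+G^{(i)}y_i)(\mathbf 1_i+G^{(i)}y_i)^T.\label{eq:rank}
\end{gather}
For $d=1,2$ put $m_d=n^{-1}\tr L_dG$, and
\[
\zeta=z-\nu w-\sum_da_d^2m_d,\qquad\chi^d=1+a_d\gamma_dm_d,\qquad
\Psi_0=\Big(\frac{|\im w|}{n\eta}\Big)^{1/2}+\frac1{n\eta}+\frac1{\sqrt n}.
\]
The matrix $G-G^{(T)}$ has bounded rank and norm at most $2/\eta$. Together with the identity $\|G^{(T)}\|_F^2=|\im\tr G^{(T)}|/\eta$, this gives $\|G^{(T)}\|_F/n\lesssim\Psi_0$.

Let $\E_i$ integrate $x_i$ and $(\xi_{ij})_j$. Since $\|D-I\|\le t$ and $\gamma_2\lesssim n^{-1/2}$, Fact~\ref{f:cov} yields
\begin{equation}\label{eq:means}
\begin{split}
\E_i\zeta_i&=z-\frac1n\tr\Big[\Big(\nu I+\sum_da_d^2L_d\Big)G^{(i)}\Big]+O_\prec\big((n^{-1/2}+t)\Psi_0\big),\\
\E_i\chi_i^d&=1+\frac{a_d\gamma_d}n\tr L_dG^{(i)}+O_\prec(t\Psi_0).
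\end{split}
\end{equation}
Replacing $G^{(i)}$ by $G$ here costs $O(1/(n\eta))$. So Fact~\ref{f:conc} gives
\begin{equation}\label{eq:point}
\zeta_i-\zeta\prec\Psi_0,\qquad\chi_i^d-\chi^d\prec\Psi_0,\qquad 1/G^{(T)}_{ii}-\zeta\prec\Psi_0\quad(i\notin T).
\end{equation}
The last bound is proved in the same way as the first.

We will insert these estimates in the exact relations
\begin{equation}\label{eq:exact}
1=\frac1n\sum_iG_{ii}\zeta_i,\qquad m_d=\frac1n\sum_iG_{ii}\chi_i^d .
\end{equation}
Let $\mathcal P_z(w)=w(Z(w)-z)$, and let $c_1$ be the small constant of \textbf{A1}. If $|w-w_c|\le c_1$, then $|w|\lesssim1$ and $|1-a_d\gamma_dw|\gtrsim1$. In that case, solving for $m_d$ shows that
\begin{equation}\label{eq:elim}
|\mathcal P_z(w)|\lesssim|1-w\zeta|+\sum_d|m_d-w\chi^d| .
\end{equation}

\paragraph{A rough bound}
Work on the high probability event where \eqref{eq:point} holds throughout $\cD$ with a factor $n^{1/100}$. Fix $E$. At $\eta=C_1$ we have $\max_i|G_{ii}-w_c|\le2/C_1<c_1$. Decrease $\eta$ for as long as this maximum is at most $c_1$.

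On that range $|G_{ii}|\lesssim1$ and $\Psi_0\lesssim n^{-1/6}$. From $G_{ii}-G_{jj}=G_{ii}G_{jj}(\zeta_j-\zeta_i)$ we get $|G_{ii}-w|\le n^{-1/7}$. From \eqref{eq:exact} and \eqref{eq:elim} we get $|\mathcal P_z(w)|\le n^{-1/7}$. Fact~\ref{f:stab} in \textbf{A1} then gives $|w-w_c|\lesssim n^{-1/14}$. So the maximum never reaches $c_1$. Throughout $\cD$ we conclude that, with high probability, $|w-w_c|\le c_1$, $|G_{ii}|\lesssim1$ and $|\zeta|\gtrsim1$. We also have
\begin{equation}\label{eq:diag}
G_{ii}-w\prec\Psi_0,\qquad 1-w\zeta\prec\Psi_0 .
\end{equation}

\paragraph{The sharp bound}
Suppose $w-w_c\prec\Lambda:=(n\eta)^{-\beta}+t$ on $\cD$ for some $\beta\in[0,1]$. This holds for $\beta=0$. Define the deterministic quantity
\[
\Psi^2=\frac{|\im w_c|+\Lambda}{n\eta}+\frac1n+t^2 .
\]
It is nonincreasing in $\eta$, and $\Psi_0\prec\Psi\lesssim n^{-1/6}$.

By \eqref{eq:rank} and $\|G^{(i)}y_i\|^2\prec n\Psi^2$, replacing $G^{(i)}$ by $G$ in \eqref{eq:means} now costs only $O_\prec(\Psi^2)$. Thus $\E_i\zeta_i-\zeta$ and $\E_i\chi_i^d-\chi^d$ are $O_\prec(\Psi^2)$. Put $Q_i=1-\E_i$. In \textbf{A5} we prove
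\begin{equation}\label{eq:fa}
\frac1n\sum_iQ_i\zeta_i\prec\Psi^2,\qquad\frac1n\sum_iQ_i\chi_i^d\prec\Psi^2 .
\end{equation}
The first relation in \eqref{eq:exact} therefore reads
\[
1=\frac wn\sum_i\zeta_i+\frac1n\sum_i(G_{ii}-w)(\zeta_i-\zeta)=w\zeta+O_\prec(\Psi^2).
\]
Likewise $m_d=w\chi^d+O_\prec(\Psi^2)$. By \eqref{eq:elim} and Fact~\ref{f:stab},
\begin{equation}\label{eq:iter}
w-w_c\prec\frac{\Psi^2}{\alpha+\Psi}\lesssim\frac1{n\eta}+\Big(\frac\Lambda{n\eta}\Big)^{1/2}+t\lesssim(n\eta)^{-(1+\beta)/2}+t,
\end{equation}
where we used $|\im w_c|\lesssim\alpha$ and $\eta\lesssim\alpha$. Finitely many iterations bring $\beta$ arbitrarily close to $1$. This proves \eqref{eq:ll}.

\paragraph{The case $t=0$}
The first bound in \eqref{eq:ll2} is the first inequality of \eqref{eq:iter} with $\beta=1$.

Take $\eta=n^{-2/3}$ and $E_++n^{-2/3+\eps'}\le E\le n$, with $\eps'>0$ small. There $|\im w_c|\lesssim\eta/\alpha$, so $\im w\prec n^{-2/3}/\alpha\le n^{-1/3-\eps'/2}$. An eigenvalue at $E$ would force $|\im w|\ge n^{-1/3}$. Since $\|H\|\le\|H\|_F\prec\sqrt n$, the bound on $\lambda_{\max}$ follows.

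Finally, let $X_i=\sqrt n(Ge)_i/G_{ii}=1+\sqrt n\,y_i^TG^{(i)}e$. Then $\E_iX_i=1$ and $X_i\prec1/\eta$, and \textbf{A5} gives $n^{-1}\sum_iQ_iX_i\prec\Psi/\eta$. By \eqref{eq:diag},
\[
e^TGe=\frac1n\sum_iG_{ii}X_i=w+O_\prec(\Psi/\eta).
\]
For $E\ge E_+$ and $\beta=1$ we have $\Psi\lesssim n^{-1/3}$, and the last claim follows. \hfill$\square$

\medskip
Applying the proposition to $f=\pm q_2$ gives $\|L_2-I\|\prec\gamma_2$. Hence, for every choice of $D$ in Fact~\ref{f:cov},
\begin{equation}\label{eq:opcov}
\|\E_iYY^T-a_1^2L_1-b^2I\|\prec n^{-1/2}.
\end{equation}

\subsection{The Gaussian component: proof of Proposition~\ref{pr:gauss}}

Put $s=b^2t_0$ and $\eta_*=n^{-2/3+\eps}$. Then $\hH^{[0]}=\widehat V+\sqrt s\,W$. Here $W=(\xi_{ij}/\sqrt n)$ is a GOE matrix, and $V,\widehat V$ are the matrices \eqref{eq:H} with $\theta\equiv1$ for the kernel $a_0+a_1q_1+\sqrt{1-t_0}\,h$. Let $Z_0,E_0,w_0$ be the versions of $Z,E_+,w_c$ for this kernel. We condition on the points, in a high probability event, and verify the hypotheses of Theorem~\ref{th:LY} in \textbf{A0}.

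\paragraph{The trivial eigenvalue}
If $a_0\le C_0/n$, let $\widetilde V=\widehat V$. If $a_0\ge c_0$, let $\widetilde V$ be the diagonal matrix of the $n-1$ nontrivial eigenvalues of $\widehat V$.

In the second case $\|\widetilde V\|\le\|V\|\lesssim1$, by Proposition~\ref{pr:local} for the kernel and its negative. By orthogonal invariance, $\hH^{[0]}$ has the same eigenvalue distribution as
\[
\begin{pmatrix}\lambda_0&\psi^T\\ \psi&B\end{pmatrix},\qquad B=\widetilde V+\sqrt s\,W',\quad\lambda_0\gtrsim\sqrt n,\quad\|\psi\|^2\lesssim s,
\]
where $W'$ is a minor of $W$. For bounded $\lambda$, the relevant Schur complement is $B-\lambda-\psi\psi^T/(\lambda_0-\lambda)$. Counting its positive eigenvalues shows that the nontrivial eigenvalues are within $O(s/\sqrt n)=o(n^{-2/3})$ of those of $B$. So we may study $B$.

Put $\tilde w(z)=n^{-1}\tr(z-\widetilde V)^{-1}$. The normalization $n^{-1}$ accounts for the variance of $W'$ when the dimension is $n-1$.

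\paragraph{Regularity}
By Proposition~\ref{pr:local} and \textbf{A6}, neither $V$ nor $\widetilde V$ has an eigenvalue above $E_0+\eta_*/2$. Let $\kappa=|E-E_0|\le c_2$ and $\eta_*\le\eta\le10$. Then \eqref{eq:ll}, \eqref{eq:ll2} and \eqref{eq:imw} give
\[
\im n^{-1}\tr(z-V)^{-1}=(1+o(1))\im w_0(z).
\]
The counting functions of $V$ and $\widetilde V$ differ by at most one. So passing to $\tilde w$ changes the left side by $O(1/(n\eta))$ in general, and by $O(\eta/(n(\kappa+\eta)^2))$ when $E\ge E_0$. These changes are $o(|\im w_0|)$ for $E\le E_0$ and $E\ge E_0$ respectively. Since $s^2\asymp n^\eps\eta_*$, Theorem~\ref{th:LY} applies.

\paragraph{Centering and scaling}
Let $\omega_0$ minimize $\omega+sw_0(\omega)$ over $\omega>E_0$. The substitution $\omega=Z_0(w)$ turns this function into $Z_0(w)+sw$. In a complex neighborhood of $w_*$,
\[
Z_0(w)+sw=Z(w)+O(t_0\gamma_2).
\]
So the minimum is $E_++o(n^{-2/3})$. Differentiating the inverse function twice gives $s^3w_0''(\omega_0)=Z''(w_*)+o(1)$. By the square root expansion in \textbf{A1}, $\omega_0-E_0\asymp s^2$. On the disc of radius $(\omega_0-E_0)/2$ about $\omega_0$, it also gives $|w_0^{(j)}|\asymp s^{1-2j}$ for $j=1,2,3$.

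On this disc $\tilde w-w_0$ is analytic, and
\[
\tilde w-w_0\prec\frac1{n\max(|\eta|,n^{-2/3})}.
\]
For $|\eta|\ge n^{-2/3}$ this is \eqref{eq:ll} with interlacing. For smaller $|\eta|$, note that the disc is at distance at least $n^{-2/3}$ from both spectra. So each transform differs from its value at $E+\ii n^{-2/3}$ by at most a constant times the modulus of its imaginary part there, which is $O_\prec(n^{-1/3})$.

Cauchy's formula now gives, on the concentric disc of half the radius,
\[
\tilde w^{(j)}-w_0^{(j)}\prec n^{-1}s^{-2-2j}\asymp n^{-3\eps}s^{1-2j},\qquad j=0,1,2 .
\]
The convex function $\omega+s\tilde w(\omega)$ therefore has its minimizer at $\omega_0+o(s^2)$. Its minimum differs from that of $\omega+sw_0(\omega)$ by $O_\prec(1/(ns))$, so it equals $E_++o(n^{-2/3})$. At the minimizer, $s^3\tilde w''=Z''(w_*)+o(1)$. Theorem~\ref{th:LY} gives the proposition. \hfill$\square$

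\subsection{The comparison: proof of Proposition~\ref{pr:comp}}

Fix $i$. For $\theta\in[0,1]$, modify $H^{[i]}$ by setting $\theta_{ij}=\theta_{ji}=\theta$ for $j\le i$. The value $\theta=1$ gives $H^{[i]}$, and $\theta=\sqrt{1-t_0}$ gives $H^{[i-1]}$.

Let $\hH'$ be the minor of $\hH$ without index $i$, and $\hG'$ its resolvent. These do not depend on $\theta$, $x_i$ or $(\xi_{ij})_j$. Off the diagonal, the $i$th column of $\hH$ is $\hat y=a_0e'+Y/\sqrt n$, where $e'$ is the restriction of $e$. Put
\[
\Sigma_\theta=\E_iYY^T,\qquad\hat\zeta(z)=z-\hH_{ii}-\hat y^T\hG'(z)\hat y,\qquad\Delta(z)=\hat\zeta(z)-1/w_*,\qquad\rho=n^{-1/3+5\eps}.
\]
By \eqref{eq:opcov}, $\|\Sigma_\theta-\Sigma_1\|\prec n^{-1/2}$, and so $\|\Sigma_\theta-\Sigma_1\|_F\prec1$.

\subsubsection{A priori bounds}
Let $|E-E_+|\le2\ell_+$, $z_0=E+\ii n^{-2/3}$ and $z=E+\ii\bar\eta$. For $H^{[i]}$, Proposition~\ref{pr:local} gives $w(z_0)-w_*\prec t_0$ and $\Psi_0(z_0)\prec t_0$. By \eqref{eq:diag}, $\zeta(z_0)-1/w_*\prec t_0$. By \textbf{A6}, the last bound in \eqref{eq:point} also holds for $\hH$. Hence
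\begin{equation}\label{eq:z0}
\hG'_{jj}(z_0)\prec1,\qquad\text{and}\qquad\Delta(z_0)\prec t_0\quad\text{when }\theta=1 .
\end{equation}
For real $\lambda$ we have $|z-\lambda|^{-1}\le n^{4\eps}|z_0-\lambda|^{-1}$. The spectral theorem then gives $|\hat\zeta(z)-\hat\zeta(z_0)|\le n^{4\eps}\im\hat\zeta(z_0)$, and
\begin{equation}\label{eq:apriori}
n^{-1}\|\hG'(z)\|_F\prec\rho,\qquad n^{-1}\im\tr\hG'(z)\prec\rho,\qquad\Delta(z)\prec\rho .
\end{equation}
So far the last bound is for $\theta=1$, but it extends to every $\theta$. Indeed, $\Delta-\E_i\Delta\prec\rho$ by Fact~\ref{f:conc} and \eqref{eq:flat}. Also $\E_i\Delta$ changes with $\theta$ by at most $n^{-1}\|\hG'\|_F\|\Sigma_\theta-\Sigma_1\|_F\prec\rho$.

\subsubsection{Reduction to three moments}
Let $\cN'$ be the smoothed counting function of $\hH'$. Since $\det(z-\hH)=\hat\zeta(z)\det(z-\hH')$,
\[
\cN(E)=\cN'(E)+\frac1\pi\Big(\arg\hat\zeta(E+\ii\bar\eta)-\arg\hat\zeta(E_++2\ell_++\ii\bar\eta)\Big).
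\]
With high probability, $\arg\hat\zeta=\im\log(1+w_*\Delta)$ with $\Delta$ small. By Taylor's formula, $F(\cN(E_1),\dots,\cN(E_k))$ is $O_\prec(\rho^4)$ plus a polynomial of degree three in the real and imaginary parts of $\Delta$ at $k+1$ points. Its coefficients are bounded functions of $\hH'$. Because $w_*$ is real, its linear part involves only imaginary parts.

Let $\varphi(\theta)$ be the $\E_i$-expectation of one monomial. Odd powers of $\sqrt{1-\theta^2}$ vanish by the symmetry of $(\xi_{ij})_{j\le i}$. So $\varphi$ is a polynomial in $\theta$ of degree at most six. Lagrange interpolation gives
\begin{equation}\label{eq:lagr}
\big|\varphi(\sqrt{1-t_0})-\varphi(1)\big|\lesssim t_0\max_{\theta\in\{0,1/6,\dots,1\}}|\varphi(\theta)-\varphi(1)| .
\end{equation}
For a cubic monomial, $\varphi(\theta)-\varphi(1)\prec\rho^3$ by \eqref{eq:apriori}. For a linear one, $\im\hG'$ is negative definite, so
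\[
|\varphi(\theta)-\varphi(1)|=n^{-1}\big|\tr[(\Sigma_\theta-\Sigma_1)\im\hG']\big|\prec n^{-1/2}\rho .
\]

\subsubsection{The quadratic monomials}
For these we claim
\begin{equation}\label{eq:quad}
\varphi(\theta)-\varphi(1)\prec\rho^2n^{-\delta/16}.
\end{equation}
Put $\eta_1=n^{-2/3+\delta/4}$ and $\rho_1=n^{-1/3-\delta/16}$. Let $u_1,\dots,u_r$ be orthonormal eigenvectors of $\hH'$ for the eigenvalues within $\eta_1$ of $E_+$. Let $A$ be $\re\hG'(z)$ or $\im\hG'(z)$, and split it spectrally:
\[
A=\sum_{j\le r}\beta_ju_ju_j^T+A_1,\qquad|\beta_j|\le1/\bar\eta\le n\rho .
\]
By \eqref{eq:ll} and interlacing, $n^{-1}\im\tr\hG'(E_++\ii\eta_1)\prec\sqrt{\eta_1}$. Therefore
\[
r\prec n\eta_1^{3/2}=n^{3\delta/8},\qquad\|A_1\|_F^2\prec n\eta_1^{-1/2}=n^2\rho_1^2 .
\]
The first bound in \eqref{eq:z0}, at $E=E_+$, gives $\|u_j\|_\infty^2\prec\eta_1^2n^{2/3}$. So $\|u_j\|_\infty\le n^{-1/4}$ with high probability. By \eqref{eq:flat}, the numbers $\mu_j=a_0\sqrt n\,u_j^Te'$ are $O_\prec(1)$, and $n^{-1/2}\|a_0A_1e'\|\prec1/(n\eta_1)\le\rho_1$.

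By Fact~\ref{f:conc} and the bound on $\|\Sigma_\theta-\Sigma_1\|_F$,
\[
\hat y^TA_1\hat y=a_0^2\,e'^TA_1e'+n^{-1}\tr A_1\Sigma_1+O_\prec(\rho_1).
\]
Also $\hH_{ii}\prec n^{-1/2}\le\rho_1$. So each of $\re\Delta$ and $\im\Delta$ has the form $\Pi+O_\prec(\rho_1)$, with
\[
\Pi=\beta_0-\frac1n\sum_{j\le r}\beta_j(\mu_j+u_j^TY)^2 .
\]
Here $\beta_0$, like $\beta_j$ and $\mu_j$, depends neither on $\theta$ nor on the variables integrated by $\E_i$. Since $\Pi\prec\rho$, we have $\beta_0\prec n^{3\delta/8}\rho$. Thus $\Pi$ is a quadratic polynomial in the $u_j^TY$, and the absolute values of its coefficients sum to $O_\prec(n^{3\delta/8}\rho)$.

A quadratic monomial is a product of two such polynomials, up to $O_\prec(\rho\rho_1)$. Under $\E_i$ the $u_j^TY$ are centered. Their covariances are bounded and change by $O_\prec(n^{-1/2})$ with $\theta$. Their joint cumulants of orders three and four are $O(n^{-\delta})$, by Fact~\ref{f:clt} and polarization. So their joint moments of order at most four change by $O_\prec(n^{-\delta})$. Hence
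\[
\varphi(\theta)-\varphi(1)\prec\rho\rho_1+\rho^2n^{3\delta/4-\delta},
\]
which proves \eqref{eq:quad}.

Summing over $i$ and using \eqref{eq:lagr}, the total change in $\E F$ is
\[
O_\prec\Big(n\rho^4+nt_0\big(\rho^3+\rho^2n^{-\delta/16}+\rho n^{-1/2}\big)\Big)
=O_\prec\big(n^{-1/3+20\eps}+n^{11\eps-\delta/16}+n^{-1/6+6\eps}\big).
\]
All three exponents are negative. \hfill$\square$

\section{Appendices}

\subsection*{A0: Tracy--Widom laws and deformed GOE matrices}

Let $W$ be an $N\times N$ GOE matrix, with variance $1/N$ off the diagonal and $2/N$ on it. The law $W_1^{(k)}$ is the limit of $(N^{2/3}(\lambda_j(W)-2))_{j\le k}$, and $W_1=W_1^{(1)}$; see \cite{TW,S}. Its marginals are continuous.

We use Theorem 2.2 of Landon and Yau \cite{LY}, restated for an upper edge after an affine change of variable. The hypotheses below imply the $\eta_*$-regularity of their Definition 2.1.

\begin{theorem}[Landon--Yau]\label{th:LY}
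Let $V$ be a deterministic symmetric $N\times N$ matrix with $\|V\|\le N^C$, and put $w_V(z)=N^{-1}\tr(z-V)^{-1}$. Let $E_0\in\R$ and $N^{-2/3}\le\eta_*\le N^{-c}$. Suppose $V$ has no eigenvalue above $E_0+\eta_*$. Suppose also that, for $\kappa=|E-E_0|\le c$ and $\eta_*\le\eta\le10$,
\[
|\im w_V(E+\ii\eta)|\asymp
\begin{cases}\sqrt{\kappa+\eta},&E\le E_0,\\ \eta/\sqrt{\kappa+\eta},&E\ge E_0.\end{cases}
\]
Let $N^c\eta_*\le s^2\le N^{-c}$. Let $\omega_V$ minimize $\omega+sw_V(\omega)$ over $\omega>\lambda_{\max}(V)$, and let $E_V$ be the minimum. Then
\[
\Big(\frac{N^{2/3}\big(\lambda_j(V+\sqrt sW)-E_V\big)}{(s^3w_V''(\omega_V)/2)^{1/3}}\Big)_{j\le k}\overset{\mathcal L}{\longrightarrow}W_1^{(k)} .
\]
\end{theorem}

\subsection*{A1: The function $Z$ and stability}

The numbers $|a_d|$, $\nu$ and $\gamma_1$ are bounded, and $\gamma_2\lesssim n^{-1/2}$. We have $w^2Z'(w)=\Phi(w)-1$, where
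\[
\Phi(w)=\nu w^2+\sum_d\Big(\frac{a_dw}{1-a_d\gamma_dw}\Big)^2 .
\]
This function increases from $0$ on the positive axis, up to its first pole if it has one. For large $n$ it reaches $1$ at a point $w_*\le2/b$.

If $|a_dw|\le|1-a_d\gamma_dw|$, the triangle inequality gives
\begin{equation}\label{eq:den}
|1-a_d\gamma_dw|\ge1/(1+\gamma_d).
\end{equation}
This applies at $w_*$. It follows that $w_*\asymp1$, $E_+\asymp1$ and $Z''(w_*)=\Phi'(w_*)/w_*^2\asymp1$. It also follows that $Z$ is analytic and bounded on a disc of fixed radius about $w_*$.

The function $Z(w)-1/w$ is the $R$-transform of the free convolution of a semicircle law with two centered and scaled Marchenko--Pastur laws. This measure has bounded support, and $w_c$ is its Cauchy transform. The relation $Z(w_c(z))=z$ extends from infinity to the upper half plane. Its imaginary part gives
\[
\nu|w_c|^2+\sum_d\Big|\frac{a_dw_c}{1-a_d\gamma_dw_c}\Big|^2<1 .
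\]
So \eqref{eq:den} holds at $w_c$. Also $|a_2w_c|\le1/(1-\gamma_2)$ and $\nu|w_c|^2\le1$, whence $|w_c|\lesssim1$ by (ii).

The inverse of $Z$ on $(0,w_*)$ continues $w_c$ as a real analytic function along $(E_+,\infty)$. By Stieltjes inversion, the support lies to the left of $E_+$. Near $E_+$, local inversion shows that $w_c$ is a power series in $(z-E_+)^{1/2}$ with real coefficients:
\[
w_c(z)=w_*-\big(2(z-E_+)/Z''(w_*)\big)^{1/2}+O(|z-E_+|).
\]
So the density has a square root edge. For bounded $z\in\cD$ this gives
\begin{equation}\label{eq:imw}
|\im w_c|\asymp\alpha\quad(E\le E_+),\qquad|\im w_c|\asymp\eta/\alpha\quad(E\ge E_+).
\end{equation}
The upper bounds hold on all of $\cD$.

\begin{fact}\label{f:stab}
There is $c_1>0$ with the following property. Consider a vertical segment of $\cD$ whose top is at height $C_1$. Let $v$ be continuous on it, with $|v-w_c|\le c_1$ and $|\mathcal P_z(v)|\le\Theta$, where $\Theta$ is nonincreasing in $\eta$. Then $|v-w_c|\lesssim\Theta/(\alpha+\sqrt\Theta)$ on the segment.
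\end{fact}

\noindent\emph{Proof.} First, $|\mathcal P_z'(w_c)|=|w_cZ'(w_c)|\gtrsim\alpha$. Near $E_+$ the two sides are comparable, by the expansion above. For other bounded $z\in\cD$ we have $|w_c|\gtrsim1$, and $|Z'(w_c)|=1/|w_c'|$ is at least the squared distance from $z$ to the support. For large $z$, $\mathcal P_z'(w_c)=-z+O(1)$.

Next, $\mathcal P_z''$ does not depend on $z$. It is bounded near $w_c$, and equals $w_*Z''(w_*)\asymp1$ at $w_*$. Put $\Lambda=|v-w_c|$. For $c_1$ small, Taylor's formula gives
\[
|\mathcal P_z(v)|\gtrsim\alpha\Lambda\quad\text{if }\Lambda\le c\alpha,\qquad|\mathcal P_z(v)|\gtrsim\Lambda^2\quad\text{if }C\alpha\le\Lambda\le c_1 .
\]
Take $c_1<c$, so that $\Lambda<c\alpha$ at the top. The set where $\Theta\le c'\alpha^2$ is an upper part of the segment. If $c'$ is small, $\Lambda$ cannot reach $c\alpha$ there, so $\Lambda\lesssim\Theta/\alpha$. On the rest of the segment, $\Lambda\lesssim\alpha+\sqrt\Theta\lesssim\sqrt\Theta$. \hfill$\square$

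\subsection*{A2: Proof of Fact~\ref{f:cov}}

We use the Funk--Hecke formula and Laplace's integral \cite{M}:
\[
\E\,q_d(g_{ij})q_{d'}(g_{il})=\mathbf 1_{d=d'}P_d(\langle x_j,x_l\rangle),\qquad P_d(s)=\E\big(s+\ii\sqrt{1-s^2}\,\omega\big)^d .
\]
Here $\omega$ is one coordinate of a uniform point on the unit sphere of $\R^{p-1}$. The quantity in parentheses has modulus at most one. So for all $d\ge3$,
\[
|P_d(s)|\le\E(s^2+\omega^2)^{3/2}\lesssim|s|^3+p^{-3/2}.
\]
For a good family this gives $\|L_d-I\|_F\lesssim n^{-1/2}\log^3n$ for all $d\ge3$.

The block condition gives $\|L_1\|\le C$. We have $P_2(s)=(ps^2-1)/(p-1)$, and the entrywise square of $L_1$ has norm at most $\|L_1\|$. So $\|L_2\|\le C$ and $\|L_2-I\|_F\prec1$.

Finally expand $h=\sum_{d\ge2}a_dq_d$. The stated covariances follow, with $R=\sum_{d\ge3}a_d^2(L_d-I)$.

\subsection*{A3: Proof of Fact~\ref{f:conc}}

The second bound follows from the first, row by row. By splitting $u$ and $A$ into $O(1)$ pieces, we may assume that all indices lie in a union $J$ of two blocks.

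\paragraph{Reduction to a Gaussian point}
The vector $\sqrt p\,x_i$ is a standard Gaussian vector conditioned to have squared norm $p$. Consider its projection on the span of $(x_j)_{j\in J}$. The density of this projection, relative to the Gaussian one, is at most the maximum of the $\chi^2_{p-|J|}$ density divided by the $\chi^2_p$ density at $p$. Since $|J|\le p/4$, this ratio is bounded, by Stirling's formula (compare \cite{DF}).

So it suffices to prove concentration about some constant when $\mathbf g=(g_{ij})_{j\in J}$ is $N(0,L_1)$. The same concentration then holds on the sphere. Taking expectations there allows us to replace the constant by the mean.

\paragraph{The Gaussian case}
On $J$ we have $L_1\ge I/8$. Write $\mathbf g=\mathbf g'+\mathbf g''$ with independent centered Gaussian summands and $\mathbf g''\sim N(0,I/8)$. Put $S=\E[U\mid\mathbf g']$ and $N=U-S$, and define $S',N'$ likewise.

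Each of $S_j$, $S'_j$ and $c_j=\E[N_jN'_j\mid\mathbf g']$ is a function of $\mathbf g'_j$. By Gaussian smoothing, these functions have polynomially bounded derivatives. We use the inequality \cite{P}
\begin{equation}\label{eq:pisier}
\|\Phi(\mathbf g')-\E\Phi(\mathbf g')\|_{L^q}\le C_q\big\|\,|\nabla\Phi(\mathbf g')|\,\big\|_{L^q}.
\end{equation}
It gives $u^T(S-\E S)\prec\|u\|$ and $\sum_jA_{jj}(c_j-\E c_j)\prec\|A\|_F$.

Given $\mathbf g'$, the pairs $(N_j,N'_j)$ are independent and centered, with conditional moments $O_\prec(1)$. Burkholder's inequality gives
\[
u^TN\prec\|u\|,\qquad N^TAN'-\sum_jA_{jj}c_j\prec\|A\|_F .
\]
This proves the linear bound.

Since $U$ is centered on the sphere, the linear bound also shows that its Gaussian mean $\E S$ has norm $O_\prec(1)$. Hence $\|AS'\|+\|A^TS\|\prec\|A\|_F$. Conditionally on $\mathbf g'$, this bounds the cross terms $N^TAS'$ and $S^TAN'$ by $O_\prec(\|A\|_F)$. It bounds the gradient of $S^TAS'$ in the same way, and \eqref{eq:pisier} finishes the proof.

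\subsection*{A4: Proof of Fact~\ref{f:clt}}

The independent Gaussian part of $u^TY$ does not affect these cumulants, so we drop it. Let $\tau=n^{-1/24}$. Let $h_\tau$ be the convolution of $h$ with a smooth probability density of width $\tau$, recentered so that $\E h_\tau(g)=0$.

The density of $g$ is $O(\exp(-s^2/4))$, so (i) gives $\E(h-h_\tau)(g)^2\lesssim\tau^{c_0}$. Let $S$ be $u^TY$ with $h_\tau$ in place of $h$. Expanding in the $q_d$ and using $\|L_d\|\le C$, we get $\E(u^TY-S)^2\lesssim\tau^{c_0}$. Both variables are $O_\prec(1)$ by Fact~\ref{f:conc}. So their first four moments differ by $O_\prec(n^{-c_0/48})$.

For $S$ we use Chatterjee's second order Poincar\'e argument \cite{C}. Write $x_i=\mathbf z/\|\mathbf z\|$ with $\mathbf z$ standard Gaussian, and regard $S$ as a function of $\mathbf z$. The first two derivatives of $\mathbf z\mapsto\sqrt p\,\mathbf z/\|\mathbf z\|$ are $O(\sqrt p/\|\mathbf z\|)$ and $O(\sqrt p/\|\mathbf z\|^2)$. Since $\|L_1\|\le C$, in every fixed $L^q$ we have
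\[
\|\nabla S\|\prec\tau^{-1},\qquad\|\nabla^2S\|_{\rm op}\prec\|u\|_\infty\tau^{-2}+p^{-1/2}\tau^{-1}\lesssim n^{-1/4}\tau^{-2}.
\]
With an independent copy $\mathbf z'$, put
\[
\Gamma=\int_0^1\big\langle\nabla S(\mathbf z),\nabla S(s\mathbf z+\sqrt{1-s^2}\,\mathbf z')\big\rangle\,ds .
\]
The Gaussian covariance identity gives $\E S^{j+1}=j\,\E S^{j-1}\Gamma$. So the third cumulant of $S$ is $2\E S(\Gamma-\E\Gamma)$, and the fourth is $3\E S^2(\Gamma-\E\Gamma)$. The Poincar\'e inequality gives $(\operatorname{Var}\Gamma)^{1/2}\prec n^{-1/4}\tau^{-3}=n^{-1/8}$. Since $\delta<\min(c_0/48,1/8)$, the fact follows.

\subsection*{A5: Fluctuation averaging}

The $\E_i$ are commuting conditional expectations. Put $Q_T=\prod_{j\in T}Q_j$. The following principle and its proof are those of \cite{EKYY}. Suppose $\Psi\ge n^{-1/2}$ and
\begin{equation}\label{eq:QT}
Q_TX_i\prec\Xi\,\Psi^{|T|-1}\qquad\text{for all }T\ni i\text{ of bounded size}.
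\end{equation}
Then $n^{-1}\sum_iQ_iX_i\prec\Xi\Psi$.

To see this, expand the absolute moment of order $2q$. Consider a term in which exactly $r$ indices occur only once. For each such index $j$, insert $\E_j+Q_j$ in every other factor. The expectation vanishes unless $Q_j$ is chosen at least once. So the term is $O_\prec(\Xi^{2q}\Psi^r)$. There are $O(n^{q+r/2})$ such terms, and $n^{-2q}n^{q+r/2}\le\Psi^{2q-r}$. Markov's inequality concludes.

We verify \eqref{eq:QT} for $\zeta_i$ and $\chi_i^d$ with $\Xi=\Psi$, and for $\sqrt n(Ge)_i/G_{ii}$ with $\Xi=1/\eta$. For $|T|=1$ it follows from Fact~\ref{f:conc}. Otherwise let $B=T\setminus\{i\}$, and define
\[
M_{jl}=z\mathbf 1_{j=l}-H_{jl}-y_j^TG^{(T)}y_l,\qquad j,l\in T .
\]
The $T\times T$ block of $G$ is $M^{-1}$. Block inversion writes each of the three variables as
\[
X_i=N_i-N_B^T\,M_{BB}^{-1}\,M_{Bi},
\]
where $N_j$ is, respectively,
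\[
M_{ij},\qquad(L_d)_{ij}+(v_i^d)^TG^{(T)}y_j,\qquad1+\sqrt n\,y_j^TG^{(T)}e .
\]
The entry $M_{jl}$ is unaffected by $\E_{j'}$ for $j'\in T\setminus\{j,l\}$. Likewise $N_j$ is unaffected by $\E_{j'}$ for $j'\in T\setminus\{i,j\}$.

Condition on the variables that have no index in $T$. The columns indexed by $T$, restricted to $T^c$, are then independent and centered. Fact~\ref{f:conc} gives $M_{jl}\prec\Psi$ for $j\ne l$, and $N_j\prec\Xi$ for $j\in B$. By \eqref{eq:point}, $|M_{jj}|\gtrsim1$ with high probability. So $\|M_{BB}^{-1}\|\prec1$. All these inverses are also deterministically bounded by $1/\eta$.

Split $M_{BB}=M_0+M_1$ into its diagonal and off-diagonal parts. Then
\[
M_{BB}^{-1}=\sum_{0\le r<|B|-1}(-M_0^{-1}M_1)^rM_0^{-1}+(-M_0^{-1}M_1)^{|B|-1}M_{BB}^{-1}.
\]
Each monomial of $X_i$ coming from the sum involves at most $|B|-1$ indices of $B$. So $Q_T$ annihilates it, as it does $N_i$. The remainder is $O_\prec(\Xi\Psi^{|B|})$. This proves \eqref{eq:QT}, and with it \eqref{eq:fa}.

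\subsection*{A6: The rank one term}

Let primes denote restriction to the complement of an index set of bounded size. By Fact~\ref{f:conc}, each coordinate of $H'e'$ is $O_\prec(n^{-1/2})$. So $\|H'e'\|\prec1$. We have the identity
\[
a_0\sqrt n\,\|e'\|^2e'=(z-H')e'-(z-\hH')e' .
\]
Taking $z=0$ gives, simultaneously for all functions $\phi$,
\begin{equation}\label{eq:flat}
\|a_0\,\phi(\hH')e'\|\prec n^{-1/2}\max_{\lambda\in\operatorname{spec}\hH'}(1+|\lambda|)\,|\phi(\lambda)| .
\end{equation}
Now let $z\in\cD$ be bounded. Inserting the identity on both sides of $\hG'$ gives
\[
a_0^2\,e'^T\hG'e'\prec(n\eta)^{-1}+n^{-1/2}.
\]
If $y$ is one of the removed columns of $H$, then \eqref{eq:flat} and Fact~\ref{f:conc} give $a_0y^T\hG'e'\prec(n\eta)^{-1}$. Finally, $\hG'-G$ has bounded rank and norm at most $2/\eta$. The proof of \eqref{eq:point} therefore also gives $1/\hG^{(T)}_{ii}-\zeta\prec\Psi_0$, including for $T=\emptyset$.

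Next let $\theta\equiv1$ and $\kappa=n^{-2/3+\eps'}$, with $\eps'>0$ small. We claim that, with high probability, no nontrivial eigenvalue of $\hH$ exceeds $E=E_++\kappa$. By \eqref{eq:ll2} we may assume $\lambda_{\max}(H)\le E_++\kappa/2$. Interlacing then settles the cases $a_0\le0$ and $a_0\ge c_0$. If $0<a_0\le C_0/n$, Proposition~\ref{pr:local} gives
\[
a_0\sqrt n\,e^T(E-H)^{-1}e\lesssim n^{-1/2}\re e^TG(E+\ii\kappa)e\prec n^{-1/6}.
\]
The left side is then less than one, so $E-\hH$ is positive definite.

\subsection*{A7: Proof of Corollary~\ref{cor}}

Take $f=\mathbf 1_{[u,\infty)}$. Then $a_0=\varpi$ and $a_1\to\phi_\varpi$, and (i)--(iii) hold. The adjacency matrix is $\sqrt nK$, so the first assertion is Theorem~\ref{th:main}.

Put $v=\varpi(1-\varpi)=a_1^2+b^2$. If $\gamma_1\to0$, then on compact sets
\[
Z(w)=1/w+vw+a_1^3\gamma_1w^2+O(\gamma_1^2).
\]
Hence $E_+=2\sqrt v+a_1^3\gamma_1/v+O(\gamma_1^2)$ and $n^{2/3}\sigma_{np}\to\sqrt v$. As $n^{2/3}\gamma_1\to\beta^{-1/2}$, the second assertion follows.

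For any $p\ge c_0n$, positivity of $a_1$ gives $E_+\ge2\sqrt v+a_1^3\gamma_1w_*^2-O(\gamma_2)$. Since $\gamma_2=o(\gamma_1)$, this proves the third.

\begin{thebibliography}{99}\small
\bibitem{BPZ} Z. Bao, G. Pan and W. Zhou. Tracy--Widom law for the extreme eigenvalues of sample correlation matrices. \emph{Electron. J. Probab.} 17, 2012.
\bibitem{BX} Z. Bao and X. Xu. Extreme eigenvalues of log-concave ensemble. arXiv:2212.11634.
\bibitem{BDER} S. Bubeck, J. Ding, R. Eldan and M. R\'acz. Testing for high-dimensional geometry in random graphs. \emph{Random Structures Algorithms} 49, 2016.
\bibitem{C} S. Chatterjee. Fluctuations of eigenvalues and second order Poincar\'e inequalities. \emph{Probab. Theory Related Fields} 143, 2009.
\bibitem{CL} G. Chen and X. Lyu. Tracy--Widom law for sample covariance matrices under quadratic form concentration. arXiv:2610.41416.
\bibitem{CS} X. Cheng and A. Singer. The spectrum of random inner-product kernel matrices. \emph{Random Matrices Theory Appl.} 2, 2013.
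\bibitem{DS} K. Davidson and S. Szarek. Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces} I, 2001.
\bibitem{DM} Y. Deshpande and A. Montanari. Sparse PCA via covariance thresholding. \emph{J. Mach. Learn. Res.} 17, 2016.
\bibitem{DF} P. Diaconis and D. Freedman. A dozen de Finetti-style results in search of a theory. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23, 1987.
\bibitem{DV} Y. Do and V. Vu. The spectrum of random kernel matrices: universality results for rough and varying kernels. \emph{Random Matrices Theory Appl.} 2, 2013.
\bibitem{EK03} N. El Karoui. On the largest eigenvalue of Wishart matrices with identity covariance when $n$, $p$ and $p/n\to\infty$. arXiv preprint, 2003.
\bibitem{EK10} N. El Karoui. The spectrum of kernel random matrices. \emph{Ann. Statist.} 38, 2010.
\bibitem{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau and J. Yin. The local semicircle law for a general class of random matrices. \emph{Electron. J. Probab.} 18, 2013.
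\bibitem{EY} L. Erd\H os and H.-T. Yau. \emph{A Dynamical Approach to Random Matrix Theory}. AMS, 2017.
\bibitem{EYY} L. Erd\H os, H.-T. Yau and J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229, 2012.
\bibitem{FMPW} Z. Fan, R. Ma, E. Paquette and Z. Wang. Anisotropic local law for non-separable sample covariance matrices. arXiv:2602.17960.
\bibitem{FM} Z. Fan and A. Montanari. The spectral norm of random inner-product kernel matrices. \emph{Probab. Theory Related Fields} 173, 2019.
\bibitem{J} I. M. Johnstone. On the distribution of the largest eigenvalue in principal components analysis. \emph{Ann. Statist.} 29, 2001.
\bibitem{KNH} D. Kogan, S. Nandy and J. Huang. Extremal eigenvalues of random kernel matrices with polynomial scaling. arXiv:2410.17515.
\bibitem{LY} B. Landon and H.-T. Yau. Edge statistics of Dyson Brownian motion. arXiv:1712.03881.
\bibitem{LuY} Y. M. Lu and H.-T. Yau. An equivalence principle for the spectrum of random inner-product kernel matrices with polynomial scalings. arXiv:2205.06308.
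\bibitem{M} C. M\"uller. \emph{Spherical Harmonics}. Lecture Notes in Math. 17, Springer, 1966.
\bibitem{PY} N. Pillai and J. Yin. Universality of covariance matrices. \emph{Ann. Appl. Probab.} 24, 2014.
\bibitem{P} G. Pisier. Probabilistic methods in the geometry of Banach spaces. In Lecture Notes in Math. 1206, Springer, 1986.
\bibitem{S} A. Soshnikov. A note on universality of the distribution of the largest eigenvalues in certain sample covariance matrices. \emph{J. Stat. Phys.} 108, 2002.
\bibitem{TW} C. Tracy and H. Widom. On orthogonal and symplectic matrix ensembles. \emph{Comm. Math. Phys.} 177, 1996.
\end{thebibliography}

\end{document}
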